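\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\bz}{\mathbf z}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Soliton Resolution and Mach Reflection\\ for the Kadomtsev--Petviashvili Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

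\begin{document}
\maketitle

\begin{abstract}
We determine the long-time behavior, ahead of the radiation zone, of solutions of the KP-II equation whose initial data consist of finitely many half-line solitons and an exponentially localized perturbation of any size. The solitons at the two ends are arbitrary, subject to a nonresonance condition, and the data are not close to an exact soliton solution. We prove that the solution resolves into a self-similar network of straight and parabolic solitons. The network is the singular set of a function given by an explicit minimization in one variable.

For V-shaped data this proves the Mach reflection predicted by Miles. Below the critical angle a stem forms and grows linearly in time, and near the wave front the solution converges to an exact soliton solution of type $(3142)$. Above the critical angle the reflection is regular. In both cases the amplification is given by Miles's formula. The proof starts from the Airy path integral of Quastel and Rodriguez, and uses its log-convexity in the initial data to exclude cancellation in the leading terms.
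\end{abstract}

\tableofcontents

\section{Half-line solitons and the limit shape}\label{sec:intro}

This paper concerns the behavior as $t\to\infty$ of solutions of the KP-II equation
\begin{equation}\label{KP}
\partial_t\phi-\tfrac12\phi\,\partial_r\phi+\tfrac1{12}\partial_r^3\phi+\tfrac14\partial_x^2\partial_r^{-1}\phi=0,\qquad \phi(0,x,r)=V(x,r),
\end{equation}
where $\partial_r^{-1}f=-\int_r^\infty f$. Put $\theta(z)=zr-z^2x-z^3t/3$. A \emph{chord} is a real interval $[p,q]$, with slope $\mu=p+q$ and half-length $\kappa=(q-p)/2>0$. Its line solitons are
\[
-2\partial_r^2\log\bigl(1+e^{2\kappa r_0+\theta(p)-\theta(q)}\bigr)
=-2\kappa^2\sech^2\bigl(\kappa(r-\mu x-(\tfrac{\mu^2}4+\tfrac{\kappa^2}3)t-r_0)\bigr).
\]
Take finitely many \emph{right} chords $[p_j,q_j]$, $j\in\cJ_+$, and \emph{left} chords $[p_j,q_j]$, $j\in\cJ_-$, with phases $r_j\in\R$. Our initial data are
\begin{equation}\label{data}
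V(x,r)=-\sum_\pm\chi(\pm x)\sum_{j\in\cJ_\pm}2\kappa_j^2\sech^2\bigl(\kappa_j(r-\mu_jx-r_j)\bigr)+W(x,r).
\end{equation}
Here $\chi$ is smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The function $W$ is real, every $\partial_r^kW$ is continuous, and for some $\delta>0$
\begin{equation}\label{W}
|\partial_r^kW(x,r)|\le C_ke^{-\delta(|x|+|r|)},\qquad k\ge0.
\end{equation}
We call the numbers $p_j,q_j$ \emph{endpoints}. The data are \emph{nonresonant} if chords on the same side have distinct slopes and all endpoints are distinct. In an exact regular soliton solution every endpoint belongs to two asymptotic solitons \cite{CK}. So nonresonant data with at least one chord are never localized perturbations of such a solution.

Quastel and Rodriguez \cite{QR} solve \eqref{KP} for such data by
\begin{equation}\label{rep}
\phi=-2\partial_r^2\log Z_V,\qquad Z_V(t,x,r)=\E e^{-I_V},\qquad
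I_V=\sum_{i\ge1}\int_\R V\bigl(y,r-\mathcal A_i^{t,x}(y)\bigr)\,dy,
\end{equation}
where $\mathcal A_i^{t,x}(y)=t^{1/3}\bar{\mathcal A}_i(t^{-2/3}y)-(y-x)^2/t$ and $\bar{\mathcal A}$ is the stationary Airy line ensemble. If \eqref{W} also holds for the $x$-derivatives of $W$, then $\phi$ is a classical solution \cite[Theorem~1.4]{QR}, and $F=\log Z_V$ satisfies
\begin{equation}\label{logKP}
F_{tr}+\tfrac14F_{xx}+\tfrac1{12}F_{rrrr}+\tfrac12F_{rr}^2=0 .
\end{equation}
Every classical solution with data $V$ that obeys the growth bounds of \cite[Theorem~3.13]{QR} equals $\phi$. If $W$ is only continuous in $x$, then \eqref{logKP} holds in distributions, by mollification and dominated convergence. Throughout, $\phi$ is the solution \eqref{rep}.

The limit is described in the variables $X=x/t$ and $R=r/t$. Linear waves have their group velocities in $\{R+X^2<0\}$, and the line traced by any line soliton lies in
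\[
\Omega=\{(X,R):R+X^2>0\}.
\]
For $(X,R)\in\Omega$, the cubic $\vartheta(z)=Rz-Xz^2-z^3/3$ increases exactly on the interval $[a,b]$, where $a,b=-X\mp\sqrt{R+X^2}$. Define the \emph{limit shape}
\begin{equation}\label{shape}
\cF(X,R)=\min_{a\le z\le b}\Bigl\{\sum_{j\in\cJ_+}\bigl[\vartheta(p_j\vee z)-\vartheta(q_j\vee z)\bigr]_+
+\sum_{j\in\cJ_-}\bigl[\vartheta(p_j\wedge z)-\vartheta(q_j\wedge z)\bigr]_+\Bigr\}.
\end{equation}
Thus all chords are cut at $z$, each keeps the part on its own side of the cut, and the cut is optimized. Let $\Gamma\subset\Omega$ be the set where $\cF$ is not differentiable.

\subsection{Main results}

\paragraph{Soliton resolution.}
The solution concentrates on $t\Gamma$, and there it consists of solitons.

\begin{theorem}\label{thm:main}
Let $V$ be nonresonant data of the form \eqref{data}. As $t\to\infty$, the following hold.
\begin{enumerate}
\item[\textup{(i)}] $\log Z_V(t,tX,tR)=t\cF(X,R)+O(\log t)$, locally uniformly on $\Omega$.
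\item[\textup{(ii)}] $\phi(t,tX,tR)\to0$, locally uniformly on $\Omega\setminus\Gamma$.
\item[\textup{(iii)}] Apart from finitely many points, $\Gamma$ consists of finitely many open arcs of lines and parabolas. Let $R=\rho(X)$ be such an arc, and let $2\kappa(X)>0$ be the jump of $\partial_R\cF$ across it. Each point of the arc has a neighborhood such that, uniformly for $(x,r)/t$ in it,
\[
\phi(t,x,r)=-2\kappa(x/t)^2\sech^2\bigl(\kappa(x/t)(r-r_*(t,x))\bigr)+o(1),
\]
where $r_*(t,x)=t\rho(x/t)+O(\log t)$.
\item[\textup{(iv)}] Let $t_n\to\infty$ and let $(x_n,r_n)/t_n$ converge to any point of $\Omega$. A subsequence of $\phi(t_n+\cdot,x_n+\cdot,r_n+\cdot)$ converges, locally uniformly on $\R^3$, to a regular soliton solution $-2\partial_r^2\log\tau$, possibly zero. Here $\log\tau$ solves \eqref{logKP}, and $\tau$ is a finite positive combination of products of exponentials $e^{\theta(p)-\theta(q)}$ with $p,q$ real.
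\end{enumerate}
\end{theorem}

A straight arc carries a soliton $[p,q]$ formed from two endpoints. They may come from different chords, in which case the soliton is not present in the data. A parabolic arc lies on $4R=(q+3X)(q-X)$ for an endpoint $q$, and there $\kappa(X)=\frac34|q+X|$. For example, a single right chord $[p,q]$ has $\cF=[\vartheta(p\vee a)-\vartheta(q\vee a)]_+$. The half-line soliton survives for $X>-(2p+q)/3$, and is continued by a parabolic soliton whose amplitude falls to zero at $X=-q$.

Such networks have been predicted by modulation theory and compared with numerical solutions. See Ryskamp, Maiden, Biondini and Hoefer \cite{RMBH} for truncated and bent solitons, Han, Kodama, Li and Sun \cite{HKLS} for one or two half-line solitons, and Wang and Hoefer \cite{WH} for modulated vertices. The rigorous theory has treated decaying data and perturbations of exact solitons. Chen \cite{Chen} proved scattering for large localized data. Mizumachi proved the stability of one line soliton \cite{Miz15}, and recently the spectral stability of Y-solitons \cite{Miz26}, as a first step towards justifying the modulation analysis. Wu \cite{Wu} studies perturbed multi-line solitons by inverse scattering, and special solutions with curved asymptotic solitons were constructed in \cite{AKK}. We know of no earlier theorem on the long-time behavior of data with unmatched half-line solitons, even a single one.

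\paragraph{Mach reflection.}
The oblique reflection of a solitary wave from a wall at $x=0$ is modeled by V-shaped data. After scaling these are
\begin{equation}\label{Vshape}
V(x,r)=-2\sech^2(r-2k|x|)+W(x,r),\qquad k>0.
\end{equation}
The right chord is $[k-1,k+1]$ and the left chord is $[-k-1,1-k]$. Put
\[
E_\pm=e^{-2(r\mp2kx-(k^2+1/3)t)},\qquad E_0=e^{-2(1+k)(r-(1+k)^2t/3)}.
\]
For $k<1$, let $\Sigma$ be the union of
\begin{align*}
&\text{the stem}&&R=\tfrac13(1+k)^2,&&|X|\le\tfrac{1-k}3,\\
&\text{the incident waves}&&R=2k|X|+k^2+\tfrac13,&&|X|\ge\tfrac{1-k}3,\\
&\text{the reflected waves}&&R=-2|X|+1+\tfrac13k^2,&&\tfrac{1-k}3\le|X|<1-\tfrac k3.
\end{align*}
For $k>1$, let $\Sigma$ be the crossing point $(0,k^2+\frac13)$.

\begin{theorem}\label{thm:mach}
Let $V$ be given by \eqref{Vshape}, with $k\ne1$ and $W$ as in \eqref{W}. Then $\phi+2\partial_r^2\log\tau\to0$ as $t\to\infty$, locally uniformly for $(x,r)/t$ in a neighborhood of $\Sigma$, where
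\[
\tau=\begin{cases}
1+E_++E_-+cE_0+\dfrac{E_+E_-}{(1-k^2)\,cE_0},&k<1,\\[8pt]
1+E_++E_-+\dfrac{k^2}{k^2-1}E_+E_-,&k>1.
\end{cases}
\]
The constant $c$ is positive, and equals $\pi k/((1+k)\sin\pi k)$ when $W=0$. In particular, the height of the crest at $x=0$, divided by the incident height, tends to $(1+k)^2$ if $k<1$ and to $4/(1+\sqrt{1-k^{-2}})$ if $k>1$.
\end{theorem}

These are the amplification factors of Miles \cite{Miles}; both tend to $4$ as $k\to1$. The two tau functions are the exact solitons of type $(3142)$ and of type O. Local convergence to them was proposed, on numerical evidence, by Chakravarty, Kao and Kodama \cite{CK,KK,Kodama}. For experiments see \cite{LYK}, and for a derivation by modulation theory see \cite{RHB}.

\begin{remark}[Scope]\label{rem:scope}
Like the theorem of Eckhaus and Schuur for KdV \cite{ES}, Theorem~\ref{thm:main} concerns the soliton region. We prove no asymptotics in the radiation zone $R+X^2\le0$, and no uniformity as $(X,R)\to\infty$. When endpoints coincide, as they do at the critical value $k=1$, we prove only (i), with error $o(t)$; see Remark~\ref{rem:resonant}.
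\end{remark}

\paragraph{The method.}
In \eqref{rep} each half-line soliton is an attracting ray, which can pull a curve out of the Airy ensemble. For exact solitons this picture appears in \cite[Section~6.4]{QR}. In Section~\ref{sec:gluing} we derive an exact Fredholm series for data that agree with two different multi-solitons at the two ends. In Section~\ref{sec:finite} we move its contours to the optimal cut in \eqref{shape}, which leaves a finite sum. The leading coefficients are determinants that depend on the data, and could a priori vanish. But $\log Z_V$ is convex in $V$, so each of them vanishes either for all data or for none (Section~\ref{sec:positive}). The same convexity gives the extension to localized perturbations (Section~\ref{sec:local}). The theorems are proved in Section~\ref{sec:proofs}.

\section{From the Airy path integral to a gluing formula}\label{sec:gluing}

The nonresonant chords and their phases are fixed from now on. We write the arguments of a potential as $(y,u)$. We take $\delta$ small in terms of the chords; in particular it is less than half the distance between any two endpoints.

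\subsection{The path integral}

Let $U(y,u)=\sum_\mu\sech^2(\delta(u-\mu y)/2)$, summed over $\mu=0$ and the slopes $\mu_j$. Call a real potential $V$ \emph{tame} if every $\partial_u^kV$ is continuous and $|\partial_u^kV|\le C_kU$. Then $|V|\le C\min\{1,e^{C|y|-\delta u}\}$. Let $P_{y,y'}(u,u')$, $y<y'$, be the Feynman--Kac kernel of $\partial_y+\partial_u^2-V$. We use three results of \cite{QR}.
\begin{enumerate}
\item[(P1)] $I_U$ has exponential moments of every order \cite[Lemma~B.3]{QR}. So for tame $V$ we have $0<Z_V<\infty$, and we may differentiate in $r$ under the expectation.
\item[(P2)] Let $T=(t^2N)^{1/3}$ and $h=2\sqrt{NT}+r$. Let $Z_N$ be the analogue of $Z_V$ for $N$ nonintersecting Brownian bridges on $[x-T,x+T]$ from $h$ to $h$. For tame $V$, $Z_N\to Z_V(t,x,r)$ as $N\to\infty$ \cite[Proposition~E.3]{QR}. By the Karlin--McGregor formula, $Z_N$ is $\det[\partial_u^k\partial_{u'}^lP_{x-T,x+T}(h,h)]_{0\le k,l<N}$ divided by its value for $V=0$.
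\item[(P3)] If $V$ is the initial value of a totally nonnegative soliton solution, then $Z_V$ is its tau function, divided by the term that dominates as $r\to\infty$ \cite[Theorem~6.4]{QR}.
\end{enumerate}
The path integral has two symmetries. The shear $V(y,u)\mapsto V(y,u+2\sigma y)$, with $(x,r)\mapsto(x+\sigma t,r-2\sigma x-\sigma^2t)$, translates the variable $z$ by $-\sigma$ and changes $\theta$ by a constant. The reflection $(y,x,z)\mapsto(-y,-x,-z)$ exchanges right and left chords.

\begin{lemma}\label{lem:crude}
The map $V\mapsto\log Z_V$ is convex on tame potentials. For $t\ge1$ and $(x,r)/t$ in a bounded set, $|\log Z_V|\le Ct$ and $|\partial_r^k\log Z_V|\le C_kt^k$ for $k\ge1$. The constants depend on $V$ only through its tame bounds.
\end{lemma}

\begin{proof}
Convexity is H\"older's inequality. The potential $-n(n+1)\kappa^2\sech^2(\kappa(u-\mu y))$ is a sheared $n$-soliton of KdV. So (P3) and H\"older's inequality give $\E e^{\lambda I_U}\le e^{C_\lambda t}$ for every $\lambda$. This bounds $Z_{\pm V}$ from above, and $Z_VZ_{-V}\ge1$ gives the lower bound. Under the probability $e^{-I_V}d\mathbb P/Z_V$, the mean of $e^{I_U}$ is therefore at most $e^{Ct}$, and the $k$th moment of $I_U$ is $O(t^k)$. Finally, $\partial_r^k\log Z_V$ is a sum of products of such moments of the variables $I_{\partial_u^jV}$, of total order at most $k$.
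\end{proof}

We shall use convexity in the following form: if $|\log Z_{V+\lambda V'}-c|\le A$ for $|\lambda|\le1$, with $c$ a constant, then
\begin{equation}\label{convex}
|\log Z_{V+\lambda V'}-\log Z_V|\le2A|\lambda|,\qquad|\lambda|\le1.
\end{equation}

\subsection{The two ends}

Let $\mathsf e_z=e^{zu-z^2y}$ and $e_j=\mathsf e_{p_j}/\mathsf e_{q_j}=e^{-2\kappa_j(u-\mu_jy)}$. For $j\in\cJ_\pm$ put
\begin{equation}\label{gamma}
\gamma_j=2\kappa_je^{2\kappa_jr_j}\prod_{l\in\cJ_\pm:\ \pm\mu_l>\pm\mu_j}\frac{(p_j-q_l)(q_j-p_l)}{(p_j-p_l)(q_j-q_l)},\qquad
\tau_\pm=\det\Bigl[\delta_{jl}+\frac{\gamma_je_j}{q_j-p_l}\Bigr]_{j,l\in\cJ_\pm}.
\end{equation}
A factor in the product is negative exactly when the two chords cross, that is, overlap without being nested.

Expand $\tau_+$ in principal minors, using Cauchy's determinant. If an index set consists of the chords of largest slope, its term equals the corresponding term of $\Pi=\prod_{j\in\cJ_+}(1+e^{2\kappa_jr_j}e_j)$. Any other set contains some $j$ and omits some $l$ with $\mu_j<\mu_l$. For $y\ge0$ its term, in $\tau_+$ or in $\Pi$, is at most
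\[
C\Pi\min\{1,e_j\}\min\{1,1/e_l\}\le C\Pi e^{-\delta(|y|+|u|)}.
\]
The same holds for $\tau_-$ and $y\le0$. Hence there is an integer $L_0\ge1$ such that, for $\pm y\ge L_0$, we have $\tau_\pm\asymp\prod_{\cJ_\pm}(1+e_j)$, and $V_\pm=-2\partial_u^2\log\tau_\pm$ differs from the sum of solitons in \eqref{data} by a function satisfying \eqref{W}.

A \emph{Riemann potential of width} $L\ge L_0$ is a tame potential that equals $V_\pm$ for $\pm y\ge L$. Every datum \eqref{data} is the sum of a Riemann potential of width $L_0$ and a function satisfying \eqref{W}.

We recall the classical wave functions of $V_\pm$; see \cite{SW,BPP}. On either side, let
\[
\Psi(z)=\mathsf e_z\Bigl(1+\sum_j\frac{w_j}{z-q_j}\Bigr),\qquad
\Psi^*(z)=\mathsf e_z^{-1}\Bigl(1+\sum_j\frac{w_j^*}{p_j-z}\Bigr),
\]
where $w_j(y,u)$ and $w_j^*(y,u)$ are determined by
\begin{equation}\label{residues}
\Res_{q_j}\Psi=\gamma_j\Psi(p_j),\qquad \Res_{p_j}\Psi^*=-\gamma_j\Psi^*(q_j).
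\end{equation}
The first system reads $w_j+\gamma_je_j\sum_lw_l/(q_l-p_j)=\gamma_je_j$, and both have determinant $\tau_\pm$. Cramer's rule gives $\sum w_j=\sum w_j^*=-\partial_u\log\tau_\pm$ and
\begin{equation}\label{wbound}
|w_j|\le C\min\{1,e_j\},\qquad|w_j-\gamma_je_j|\le Ce_j\max_l\min\{1,e_l\},
\end{equation}
and likewise for $w_j^*$. The function $(\partial_y+\partial_u^2-V_\pm)\Psi$ satisfies \eqref{residues} and is $\mathsf e_zO(1/z)$, so it vanishes. In the same way $\Psi^*$ solves the adjoint equation. For $y<y'$ in the same end,
\begin{equation}\label{propagator}
P_{y,y'}(u,u')=\frac1{2\pi i}\int_{\Re z=\sigma}\Psi(y,u;z)\Psi^*(y',u';z)\,dz,
\end{equation}
with $\sigma$ to the right, or to the left, of all endpoints. Indeed, the two choices agree, because the residues at $p_j$ and $q_j$ cancel, and the integral solves the equation. For small $s=y'-y$, take $|\sigma|=|u-u'|/2s+s^{-1/2}$ with the sign of $u'-u$. Then the integral differs from the heat kernel by $O(e^{-(u-u')^2/4s})$, so it has the right limit as $s\downarrow0$.

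Now let $V$ be a Riemann potential of width $L$, and transport the wave functions to $y=0$:
\[
\psi(u;q)=\int P_{0,L}(u,u')\Psi_+(L,u';q)\,du',\qquad
\psi^*(u;p)=\int\Psi_-^*(-L,u';p)P_{-L,0}(u',u)\,du'.
\]
For real $\alpha<\beta$ that are not endpoints, let
\begin{align*}
\cP_\alpha&=\{\Re p=\alpha\}\cup\{p_i:i\in\cJ_-,\ p_i<\alpha<q_i\},\\
\cQ_\beta&=\{\Re q=\beta\}\cup\{q_j:j\in\cJ_+,\ p_j<\beta<q_j\}.
\end{align*}
The lines, oriented upwards, carry the measure $dz/2\pi i$. The remaining points, called \emph{atoms}, carry unit mass. The atoms are poles of $\psi$ and $\psi^*$, and there we set
\[
\psi(q_j):=\Res_{q_j}\psi=\gamma_j\psi(p_j),\qquad \psi^*(p_i):=-\Res_{p_i}\psi^*=\gamma_i\psi^*(q_i).
\]
On the lines let $\hat q=q$, $\hat p=p$, $\psi_0=e^{qu}$ and $\psi_0^*=e^{-pu}$. At the atoms let $\hat q_j=p_j$, $\hat p_i=q_i$, $\psi_0=\gamma_je^{p_ju}$ and $\psi_0^*=\gamma_ie^{-q_iu}$. By \eqref{wbound} and Duhamel's formula, for all $u$,
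\begin{equation}\label{jost}
\begin{aligned}
e^{-u\Re q}|\psi|+e^{(\delta-\Re\hat q)u}|\psi-\psi_0|&\le C'e^{CL+L(\Im q)^2},\\
e^{u\Re p}|\psi^*|+e^{(\delta+\Re\hat p)u}|\psi^*-\psi_0^*|&\le C'e^{CL+L(\Im p)^2}.
\end{aligned}
\end{equation}
The constants depend on $V$ only through its tame bounds. Define functions of $(p,q)$ by
\[
B(\Lambda)=\frac{\psi_0^*\psi_0(\Lambda)}{\hat q-\hat p},\qquad
K_\Lambda=\int_{-\infty}^\Lambda\psi^*\psi\,du-B(\Lambda),\qquad
\varrho(u)=\psi^*\psi-\psi_0^*\psi_0 .
\]
Then $\partial_\Lambda K_\Lambda=\varrho(\Lambda)$. By \eqref{jost}, $K_\infty$ exists whenever $\Re(\hat q-\hat p)<\delta$, and it equals $\int_\R\psi^*\psi\,du$ if $\Re(\hat q-\hat p)<0$.

\subsection{The gluing formula}

Let $\mathsf T$ be a finite complex measure on a product of two subsets of $\C$ at positive distance. Put
\begin{equation}\label{series}
\cD(\mathsf T)=\sum_{n\ge0}\frac1{n!}\int\det\Bigl[\frac1{q^{(k)}-p^{(l)}}\Bigr]_{k,l=1}^n\prod_{k=1}^n\mathsf T(dp^{(k)},dq^{(k)}).
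\end{equation}
By Hadamard's inequality this is an entire function of $\mathsf T$ in total variation. Write $[K]_{\alpha,\beta}$ for the measure on $\cP_\alpha\times\cQ_\beta$ with density $e^{\theta(p)-\theta(q)}K(p,q)$. Write $[j]$ for the point mass at $(p_j,q_j)$ of weight $\gamma_je^{\theta(p_j)-\theta(q_j)}$.

\begin{theorem}\label{thm:gluing}
Let $m\in\R$ and $0<\eta<\delta/4$, and suppose that $[m-\eta,m+\eta]$ contains no endpoint except possibly $m$. Let $V$ be a Riemann potential of width $L$. If $|x+mt|\le\eta t/20$ and $L\le\eta t/20$, then
\begin{equation}\label{gluing}
Z_V(t,x,r)=\cD\Bigl([K_\infty]_{m-\eta,m+\eta}+\sum_{j\in\cJ_+:\,p_j\ge m}[j]+\sum_{i\in\cJ_-:\,q_i\le m}[i]\Bigr).
\end{equation}
In particular $Z_V$ extends to an entire function of $r$.
\end{theorem}

\begin{proof}
After a shear we may assume that $m=\eta/20$ if $m$ is the left endpoint of a right chord, and $m=-\eta/20$ otherwise. Then $\alpha=m-\eta<0<\beta=m+\eta$, the point $0$ is not an endpoint, and $|x|\le\eta t/10$. The sums in \eqref{gluing} are over $p_j>0$ and $q_i<0$. We compute $Z_N$ of (P2) for large $N$.

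\textit{Step 1: a bilinear form.} Let $g(z)=1/\mathsf e_z(x+T,h)$ and $g^*(z)=\mathsf e_z(x-T,h)$. Consider functions
\[
G=g\Bigl(\pi+\sum_{j\in\cJ_+}\frac{c_j}{z-p_j}\Bigr),\qquad
F=g^*\Bigl(\pi^*+\sum_{i\in\cJ_-}\frac{c_i}{q_i-z}\Bigr),
\]
where $\pi,\pi^*$ are polynomials of degree less than $N$. Call them \emph{constrained} if
\begin{equation}\label{constraints}
\Res_{p_j}G+\gamma_jG(q_j)=0,\qquad-\Res_{q_i}F+\gamma_iF(p_i)=0.
\end{equation}
Put $(F,G)=\frac1{2\pi i}\int_{i\R}FG\,dz$. We claim that for constrained $F$ and $G$,
\begin{equation}\label{form}
\int_\R\Bigl(\int_{\cP_\alpha}\psi^*F\Bigr)\Bigl(\int_{\cQ_\beta}\psi G\Bigr)du
=(F,G)+\iint_{\cP_\alpha\times\cQ_\beta}FK_\infty G=:\mathcal B(F,G).
\end{equation}
By Fubini's theorem on $u<\Lambda$, this says that $\iint FB(\Lambda)G\to(F,G)$ as $\Lambda\to\infty$. If $m=p_j$ for a right chord, move the $q$-line into $0<\Re q<p_j$. By \eqref{constraints} the residue cancels the atom $q_j$. If $m=q_i$ for a left chord, move the $p$-line in the same way. Now every term containing an atom has $\Re(\hat q-\hat p)<0$, and tends to zero. In the remaining term move the $q$-line just to the left of the $p$-line. The residue at $q=p$ gives $(F,G)$ and the rest tends to zero. This proves \eqref{form}.

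The functions $F=\partial_u^k\Psi_-(x-T,h)$ and $G=\partial_u^l\Psi_+^*(x+T,h)$, $k,l<N$, are constrained by \eqref{residues}. Their polynomial parts have leading terms $z^k$ and $(-z)^l$, as for $V=0$. Apply \eqref{propagator} in both ends, and move the lines to $\alpha$ and $\beta$. The residues of a chord cancel if both endpoints are crossed, and give its atom if only one is. So the entries of the determinant in (P2) are the numbers \eqref{form}. Hence $Z_N$ is the determinant of $\mathcal B$ on the constrained functions, in bases whose pole-free parts $g^*\pi^*$ and $g\pi$ are biorthonormal for $(\cdot,\cdot)$.

\textit{Step 2: removing the constraints.} Consider the bilinear form
\[
\mathcal B(F,G)+\sum_{j\in\cJ_+}\lambda_j\bigl(\Res_{p_j}G+\gamma_jG(q_j)\bigr)+\sum_{i\in\cJ_-}\bigl(-\Res_{q_i}F+\gamma_iF(p_i)\bigr)\lambda_i
\]
in the unconstrained variables $(F,(\lambda_j))$ and $(G,(\lambda_i))$. As coordinates use the pole-free parts, the signed residues and the $\lambda$'s. On functions with zero polynomial part, the systems \eqref{constraints} have determinants $\tau_+(x+T,h)$ and $\tau_-(x-T,h)$. So the form has determinant $Z_N\tau_+(x+T,h)\tau_-(x-T,h)$. This tends to $Z_V$, since $h/T\to\infty$.

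Deleting the terms with $K_\infty$ or $\gamma$ leaves a triangular form of determinant $1$. The deleted terms are the integral of $F(p)G(q)$ against $K_\infty+\sum\gamma_j\delta_{(p_j,q_j)}$, with the sum over all chords, if we read $F(p_j)$ as $\lambda_j$ for $j\in\cJ_+$ and $G(q_i)$ as $\lambda_i$ for $i\in\cJ_-$. So the determinant is the Fredholm series of this measure against the kernel $C_N(q,p)$ of the inverse of the triangular form.

To compute $C_N$, let $F_k,G_k$, $k<N$, be biorthonormal bases of the pole-free functions. Let $G^j$ have a single pole, at $p_j$ with residue $1$, and be orthogonal to all $F_k$. Let $F^i$ have a single pole, at $q_i$ with residue $-1$, and be orthogonal to all $G_k$. Solving the triangular system gives $C_N(q,p)=\sum_{k<N}G_k(q)F_k(p)$, except that
\begin{equation}\label{CN}
C_N(q,p_j)=G^j(q),\qquad C_N(q_i,p)=F^i(p),\qquad C_N(q_i,p_j)=-(F^i,G^j)
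\end{equation}
for $j\in\cJ_+$ and $i\in\cJ_-$.

\textit{Step 3: the limit.} By Lemma~\ref{lem:hermite}, $|C_N(q,p)|\le C\mathsf a_N(q)\mathsf b_N(p)$. The point masses absent from \eqref{gluing} have $\mathsf a_N(q_j)\mathsf b_N(p_j)\to0$. At all other points, $\mathsf a_N(z)$ and $\mathsf b_N(z)$ are at most $Ce^{-\eta t(\Im z)^2/8}$, and $C_N(q,p)\to e^{\theta(p)-\theta(q)}/(q-p)$. Since $L\le\eta t/20$, the bounds \eqref{jost}, Hadamard's inequality and dominated convergence give \eqref{gluing}.
\end{proof}

\section{From the gluing formula to a finite sum}\label{sec:finite}

Fix $(X,R)\in\Omega$, put $m=-X=(a+b)/2$, and let $z_0$ be a minimizer in \eqref{shape}. By reflection we may assume that $z_0\le m$. Adding a constant to $\theta$ changes nothing in \eqref{gluing}, so we normalize $\theta(z_0)=\vartheta(z_0)=0$. Let $z_-\le a$ and $z_+>b$ be the other zeros of $\vartheta$. Let $f_j\ge0$ be the summand of chord $j$ in \eqref{shape} at $z=z_0$, so that $\cF(X,R)=\sum f_j$. For chords whose right endpoint is at least $z_0$,
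\begin{equation}\label{minmax}
\begin{aligned}
\vartheta(q_j)+f_j&=\max\{\vartheta(q_j),\vartheta(p_j\vee z_0)\},&&j\in\cJ_+,\\
\vartheta(p_i)-f_i&=\min\{\vartheta(p_i),\vartheta(p_i\vee z_0)\},&&i\in\cJ_-.
\end{aligned}
\end{equation}

Fix $d>0$ smaller than the distance between any two distinct points among $a,b,m,z_0$ and the endpoints. The parameter $\eta$ will be much smaller than $d$. In the \emph{interior case} $z_0>a$, let $\zeta=z_0-d$. In the \emph{boundary case} $z_0=a$, let $\zeta=z_0-\eta$ if $z_0=p_i$ for a left chord, and $\zeta=z_0+\eta$ otherwise. Put
\begin{align*}
J&=\{j\in\cJ_+:p_j\le z_0,\ q_j\ge z_+\},\qquad I=\{i\in\cJ_-:p_i\le z_-,\ p_i<\zeta<q_i\},\\
S&=\{j\in\cJ_+:p_j>\zeta,\ \vartheta(p_j)\ge\vartheta(q_j)\}\cup\{i\in\cJ_-:q_i\le z_0,\ \vartheta(p_i)\ge\vartheta(q_i)\}.
\end{align*}
Let $\cP$ consist of the $p_i$, $i\in I$, together with the line $\Re p=\zeta$ in the boundary case. On $\cP\times\{q_j:j\in J\}$ we have $\Re(\hat q-\hat p)<0$, so $K_\infty=\int\psi^*\psi$ there. Let $\mathsf M$ be the sum of $\sum_{j\in S}[j]$ and of the measure with density $e^{\theta(p)-\theta(q)}\int\psi^*\psi$ on this set.

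\begin{proposition}\label{prop:finite}
For small $\eta$ there is $c>0$ such that, as $t\to\infty$,
\[
Z_V(t,x,r)=\cD(\mathsf M)+O\bigl(e^{t\cF(X,R)-ct}\bigr).
\]
This is uniform for $|x-tX|+|r-tR|\le\eta t/20$ with $\Im r$ bounded, and for Riemann potentials of width $L\le\sqrt t$ with given tame bounds.
\end{proposition}

The kernel $K_\infty$ exists only while the two lines are close, so we cannot simply move them. Instead we split off the tail of the $u$-integral piece by piece, and leave each piece on a line adapted to its height.

\begin{proof}
\textit{Step 1: moving a line.} Let $\Lambda<\infty$, $\alpha\le m-\eta$ and $\beta=m+\eta$. Suppose that
\[
\mathsf T=[K_\Lambda]_{\alpha,\beta}+\sum_{i\in\cJ_-:\,q_i\le m}[i]+\mathsf T',
\]
where $\mathsf T'$ is carried by $\Re q>m$. We claim that $\cD(\mathsf T)$ is unchanged when $\alpha$ is lowered to $\alpha'$, provided that we add
\begin{enumerate}
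\item[(a)] the mass $[j]$, for each right chord with $\alpha'<p_j<\alpha$ and $q_j>\beta$;
\item[(b)] the measure with density $-e^{\theta(p)-\theta(q)}B(\Lambda)$ on $\{p_i\}\times\cQ_\beta$, for each left chord with $\alpha'<p_i<\alpha$.
\end{enumerate}
The derivative of $\cD$ in the direction $\delta_{(p,q)}$ is the first minor $D(p,q)$, which is \eqref{series} with an extra row $q$ and an extra column $p$. In $\Re p<m$ it is meromorphic in $p$, with poles only at the points $q_i$, $i\in\cJ_-$. These poles come from the masses $[i]$. Expanding along the extra column shows that $F(p)=e^{\theta(p)}D(p,q)$ satisfies $\Res_{q_i}F=\gamma_iF(p_i)$.

Now move the line in $\int_{\cP_\alpha}FK_\Lambda$ to the left. This is allowed by \eqref{jost} and the Gaussian decay of $e^{\theta(p)}$. At $q_i$, $i\in\cJ_-$, the residue of $F$ creates the atom $p_i$. At $p_i$ the residue of $\psi^*$ cancels the part $\int_{-\infty}^\Lambda\psi^*\psi$ of that atom, and leaves (b). At $p_j$, $j\in\cJ_+$, the function $-B(\Lambda)$ with $q=q_j$ has residue $\gamma_j$, which gives (a). So the derivative of $\cD$ vanishes along the segment joining the old measure to the new one. This proves the claim.

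\textit{Step 2: the tails.} Put $f(q_j)=f_j$ for right chords, $f(p_i)=f_i$ for left chords, and $f=0$ elsewhere. We measure sizes by
\[
\|\mathsf T\|=\int e^{-t(f(p)+f(q))}\,|\mathsf T|(dp,dq).
\]
Constants $C$ in exponents will not depend on $\eta$. For $s\ge0$ let $\varpi(s)=\max_{z_0\le z\le m}(zs-\vartheta(z))$. Since $\vartheta$ is strictly convex on $[z_0,m]$, the maximizer $z(s)$ is continuous and nondecreasing. It equals $z_0$ at $s=0$ and $m$ for large $s$. If $|\alpha-z(s)|\le C\eta$, then for $p\in\cP_\alpha$ and $q\in\cQ_\beta$,
\begin{equation}\label{exponents}
\begin{aligned}
s\Re\hat q-\vartheta(\Re q)-f(q)&\le\varpi(s)+C\eta(1+s),\\
-s\Re\hat p+\vartheta(\Re p)-f(p)&\le-\varpi(s)+C\eta(1+s).
\end{aligned}
\end{equation}
On the lines this is the definition of $\varpi$. At an atom $q_j$ it follows from \eqref{minmax}, as $p_j\vee z_0\in[z_0,m]$. At an atom $p_i$ we have $q_i>\alpha$, and \eqref{minmax} gives $\vartheta(p_i)-f_i\le\vartheta(\alpha)+C\eta$.

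Let $\epsilon=\sqrt\eta$. Choose $\infty=s_0>s_1>\dots>s_n=\epsilon$ and $m-\eta=\alpha_1\ge\dots\ge\alpha_n\ge\alpha_{n+1}=\zeta$, avoiding the endpoints, so that $|\alpha_k-z(s)|\le2\eta$ for $s_k\le s<s_{k-1}$. Start from \eqref{gluing}. For $k=1,\dots,n$, write
\[
K_{ts_{k-1}}=K_{ts_k}+\int_{ts_k}^{ts_{k-1}}\varrho\,du,
\]
leave the integral on the line $\alpha_k$, and move the line of $K_{ts_k}$ to $\alpha_{k+1}$. Collect the integrals and the terms (b) in a measure $\mathsf E$.

By \eqref{jost} and \eqref{exponents}, $\|[\varrho(ts)]_{\alpha_k,\beta}\|\le e^{t(C\eta(1+s)-\delta s)}$ for large $t$. A term (b) with $k<n$ obeys the same bound at $s=s_k$, because $|p_i-z(s_k)|\le C\eta$ and $\hat p_i\ge p_i+\delta$. For $k=n$ only $p_i=z_0$ can occur, and then $\varpi(\epsilon)-\epsilon q_i\le(z(\epsilon)-q_i)\epsilon\le-\delta\epsilon/2$. So $\|\mathsf E\|\le e^{-\delta\epsilon t/3}$ for small $\eta$ and large $t$.

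\textit{Step 3: the remaining terms.} Move the $q$-line of $K_{\epsilon t}$ to $m+d$. This crosses no singularity of $K_{\epsilon t}$ or of the first minor. The part of $[K_{\epsilon t}]_{\zeta,m+d}$ with given real parts of $p$ and $q$ has norm at most
\[
\exp t\bigl\{\vartheta(\Re p)-f(p)-\vartheta(\Re q)-f(q)+C\epsilon\bigr\}.
\]
By \eqref{minmax}, $\vartheta(\Re q)+f(q)$ is zero at $q_j$, $j\in J$, and is a fixed positive number otherwise. Likewise $\vartheta(\Re p)-f(p)$ is $O(\eta)$ on $\cP$, and is a fixed negative number otherwise. So all parts outside $\cP\times\{q_j:j\in J\}$ are exponentially small. On that set, replacing $K_{\epsilon t}$ by $K_\infty$ costs $e^{(C\eta-\delta\epsilon)t}$.

Every mass $[j]$ with $j\in S$ is present, either from \eqref{gluing} or from (a), since a right chord in $S$ has $q_j>b$. These masses have norm at most $e^{C\eta t}$. Every other mass that is present has $\vartheta(p_j)-\vartheta(q_j)-f_j<0$. This is clear unless $j$ is a left chord with $z_0<q_j\le m$, and then it follows from \eqref{minmax}. We conclude that
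\[
Z_V=\cD(\mathsf M+\mathsf E'),\qquad\|\mathsf M\|\le e^{C\eta t},\qquad\|\mathsf E'\|\le e^{-\delta\epsilon t/4}.
\]

\textit{Step 4: the series.} The determinant in \eqref{series} vanishes if a value of $p$, or of $q$, is repeated. So the weights removed in the norm contribute at most $e^{t\sum f_j}$ to each term, and each term has at most $n_0=|\cJ_+|+|\cJ_-|$ factors $\mathsf M$. By Hadamard's inequality,
\[
|\cD(\mathsf M+\mathsf E')-\cD(\mathsf M)|\le C_\eta e^{t\cF(X,R)}(1+\|\mathsf M\|)^{n_0}\|\mathsf E'\|.
\]
Since $\epsilon=\sqrt\eta$, this proves the proposition.
\end{proof}

\section{Positivity of the leading terms}\label{sec:positive}

The series $\cD(\mathsf M)$ is a finite sum of terms $Z_\omega$, indexed by \emph{configurations} $\omega=(S',I',J')$. Here $S'\subset S$, $I'\subset I$ and $J'\subset J$ are disjoint, and $l=|J'|-|I'|\ge0$ is the number of variables $\xi_1,\dots,\xi_l$ on the line $\Re p=\zeta$. In the interior case $l=0$. The configuration \emph{uses} the endpoints $p_j$, $j\in S'\cup I'$, and $q_j$, $j\in S'\cup J'$. Put
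\[
\ell_\omega(t,x,r)=\sum_{\text{used }p}\theta(p)-\sum_{\text{used }q}\theta(q)+l\,\theta(z_0).
\]
With the rows and columns ordered consistently,
\begin{equation}\label{Zomega}
Z_\omega=\frac{e^{\ell_\omega-l\theta(z_0)}}{l!}\prod_{j\in S'}\gamma_j\int\det\Bigl[\frac1{q-p}\Bigr]\det\Bigl[\int\psi^*(p)\psi(q_j)\,du\Bigr]\prod_{k=1}^le^{\theta(\xi_k)}\frac{d\xi_k}{2\pi i}.
\end{equation}
The first determinant involves all used endpoints and the $\xi_k$. In the second, $j\in J'$, and $p$ runs over the $p_i$, $i\in I'$, and the $\xi_k$.

Call $\omega$ \emph{leading} if it contains every chord with $f_j>0$. Then $\ell_\omega(1,X,R)=\cF(X,R)$. By Step 4 above, the other terms can be absorbed in the error of Proposition~\ref{prop:finite}. Call $j\in S$ \emph{optional} if $\vartheta(p_j)=\vartheta(q_j)\ne0$. The \emph{pattern} of $\omega$ is the set of endpoints among $z_-,z_0,z_+$ that it uses.

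\begin{lemma}\label{lem:config}
There is a leading configuration. A leading configuration is determined by its pattern and its set of optional chords, and the latter is arbitrary. In the boundary case two patterns can differ only at $z_+$.
\end{lemma}

\begin{proof}
Let $J_0=\{j\in\cJ_+:p_j<z_0,\ q_j>z_+\}$ and $I_0=\{i\in\cJ_-:p_i<z_-,\ q_i>z_0\}$. Regard the sum in \eqref{shape} as a function of $\vartheta(z)$. Its right derivative at $z_0$ is $|J|-|I_0|$, so $|J|\ge|I_0|$. In the interior case its left derivative is $|J_0|-|I|$, so $|I|\ge|J_0|$, and we can choose $J_0\subset J'\subset J$ and $I_0\subset I'\subset I$ of equal size. In the boundary case $I=I_0$, and we take $I'=I$ and $J'=J$. In both cases the remaining chords with $f_j>0$ lie in $S$, and we let them form $S'$.

A right chord with $f_j>0$ always uses $q_j$, and it lies in both $S$ and $J$ only if $p_j=z_0$. If a right chord has $f_j=0$ and is not optional, it can use only endpoints where $\vartheta=0$. The same holds for left chords. In the boundary case, the choice of $\zeta$ implies that an endpoint at $z_0=z_-$ is always used if it is the right endpoint of a left chord, and is never used otherwise.
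\end{proof}

Write $\bz=(t,x,r)$. We say that $\bz_n\in\R^3$ \emph{approaches} $(X,R)$ if $t_n\to\infty$ and $(x_n,r_n)/t_n\to(X,R)$. From now on $\omega$ is always leading.

\begin{proposition}\label{prop:leading}
There are functions $N_\omega>0$, independent of $V$, and constants $C_\omega(V)>0$ for each Riemann potential $V$, such that if $\bz_n$ approaches $(X,R)$, then
\begin{equation}\label{asym}
Z_V(\bz_n+\bz)=\sum_\omega\bigl(C_\omega(V)+o(1)\bigr)N_\omega(\bz_n)e^{\ell_\omega(\bz)},
\end{equation}
locally uniformly in $\bz\in\R^2\times\C$. Moreover:
\begin{enumerate}
\item[\textup{(i)}] $\log N_\omega(\bz_n)=t_n\cF_\omega(x_n/t_n,r_n/t_n)+O(\log t_n)$, where $\cF_\omega$ has Lipschitz gradient near $(X,R)$ and is tangent there to $\ell_\omega(1,\cdot,\cdot)$. In the interior case $N_\omega=e^{\ell_\omega}$.
\item[\textup{(ii)}] For potentials of width $L$ with given tame bounds, $C_\omega(V)\le e^{CL}$. If $L\le t_n^{1/3}$ and $n$ is large, then $|Z_V(\bz_n+\bz)|\le e^{CL}\sum_\omega N_\omega(\bz_n)$ for bounded $\bz$.
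\item[\textup{(iii)}] $\log C_\omega$ is convex.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1: the asymptotics.} In the interior case \eqref{Zomega} reads $Z_\omega=C_\omega(V)e^{\ell_\omega}$, and $|C_\omega|\le e^{CL}$ by \eqref{jost}. The same holds whenever $l=0$.

Now let $l\ge1$. The first determinant in \eqref{Zomega} has a simple pole at $\xi_k=z_0$ if $z_0=q_i$ for a left chord. The second has one if $z_0=p_i$ for a left chord, or if $z_0=p_j$ with $j\in J'$. In the last case the entry $\int\psi^*(\xi)\psi(q_j)$ is continued by $K_\infty$, and its residue is $\gamma_j$. Let $\varepsilon=1$ in these three cases, which exclude each other, and $\varepsilon=0$ otherwise. Both determinants are antisymmetric in $\xi$. So $Z_\omega=e^{\ell_\omega-l\theta(z_0)}\cI[H_\omega]$, where
\begin{equation}\label{calI}
\cI[H]=\int_{\Re\xi_k=\zeta}\Delta(\xi)^2H(\xi)\prod_{k=1}^l\frac{e^{\theta(\xi_k)}}{(\xi_k-z_0)^\varepsilon}\frac{d\xi_k}{2\pi i},
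\end{equation}
$\Delta$ is the Vandermonde determinant, and $H_\omega$ is symmetric and holomorphic for $|\Re\xi_k-z_0|\le2\eta$. By \eqref{jost} and Cauchy's estimates, $|H_\omega|\le e^{CL}\prod_ke^{3L(\Im\xi_k)^2}$. The shift by $\bz$ multiplies $H_\omega$ by $\prod_ke^{\theta(\xi_k)}$, with $\theta$ evaluated at $\bz$. Put
\[
N_\omega=e^{\ell_\omega-l\theta(z_0)}|\cI[1]|,\qquad C_\omega(V)=H_\omega(z_0,\dots,z_0)\operatorname{sgn}\cI[1].
\]
Lemma~\ref{lem:saddle} shows that the sign is eventually a fixed one, and gives (i). By (i), the error in Proposition~\ref{prop:finite} is $o(N_\omega)$. So the same lemma gives \eqref{asym} and (ii). It remains to prove that the real numbers $C_\omega(V)$ are positive, and (iii).

\textit{Step 2: $C_\omega$ is not identically zero.} Letting the $\xi_k$ coalesce, and using Cauchy's determinant, we find
\[
C_\omega(V)=c_\omega\det\Bigl[\int_\R\varphi_k^*\varphi_{k'}\,du\Bigr],
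\]
where $c_\omega\ne0$ does not depend on $V$. The $\varphi_k$ are the functions $\psi(q_j)$, $j\in J'$. The $\varphi_k^*$ are the $\psi^*(p_i)$, $i\in I'$, and the first $l$ Laurent coefficients of $\psi^*$ at $z_0$. There is one exception: if $l\ge1$ and $z_0=p_j$ with $j\in J'$, expansion along the row of residues removes $\psi(q_j)$ and the last Laurent coefficient. By \eqref{jost}, as $u\to\infty$ the $\varphi_k$ behave like distinct exponentials $e^{p_ju}$, and the $\varphi_k^*$ like distinct functions $e^{-q_iu}$ and $u^ne^{-z_0u}$. So each family is linearly independent.

Choose $V$ vanishing for $|y|\le1/2$. Then both families are real analytic in $u$. Add to $V$ the potential $\delta_n(y)v(u)$, where $v\in C_c^\infty$ and $\delta_n$ is a smooth approximate identity with shrinking support. By the Feynman--Kac formula, the entries of the determinant converge to $\int\varphi_k^*e^{-v}\varphi_{k'}$. If $C_\omega$ vanished identically, Andr\'eief's identity would give
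\[
\int\det[\varphi_k^*(u_{k'})]\det[\varphi_k(u_{k'})]\prod_ke^{-v(u_k)}\,du_k=0
\]
for all $v$. Differentiating in $v$ in directions with small disjoint supports, we would find that the product of the two determinants vanishes. This is impossible, since both are real analytic and neither is zero.

\textit{Step 3: one configuration of each pattern.} In the interior case, call a point of $\{z_-,z_0,z_+\}$ occupied if it is a used left endpoint or an unused right endpoint. Apart from the optional chords and a fixed linear form, $\ell_\omega$ is the sum of $\theta$ over the occupied points, and their number does not depend on $\omega$. Given a pattern, choose $(x',r')$ so that $zr'-z^2x'$ is larger at its occupied points than at the other ones. In the boundary case, choose $(x',r')$ so that $\theta(z_+)-\theta(z_0)$ has the sign that favors the pattern. For a generic such choice, $\ell_{\omega'}(0,x',r')$ has a unique maximizer $\omega$, and $\omega$ has the given pattern.

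Along $\bz_n=(n,nX+n^{1/3}x',nR+n^{1/3}r')$, part (i) gives $N_{\omega'}/N_\omega\to0$ for $\omega'\ne\omega$. Therefore
\[
C_\omega(V)=\lim_{n\to\infty}Z_V(\bz_n)/N_\omega(\bz_n)
\]
for every Riemann potential. So $C_\omega\ge0$, and $C_\omega$ inherits log-convexity from $Z_V$. Take $V_1$ with $C_\omega(V_1)\ne0$. For any Riemann potential $V$, the potential $2V_1-V$ is also one, and
\[
0<C_\omega(V_1)^2\le C_\omega(V)\,C_\omega(2V_1-V).
\]
Hence $C_\omega(V)>0$.

\textit{Step 4: the optional chords.} By Cauchy's determinant, adding an optional chord $j$ multiplies $C_\omega$ by the constant
\[
\frac{\gamma_j}{q_j-p_j}\Bigl(\frac{z_0-p_j}{z_0-q_j}\Bigr)^l\prod_{\text{used }p}\frac{p-p_j}{p-q_j}\prod_{\text{used }q}\frac{q-q_j}{q-p_j}.
\]
Its sign is $(-1)^\nu\operatorname{sgn}\gamma_j$, where $\nu$ is the number of used endpoints in $(p_j,q_j)$. Let $j$ be a right chord; the other case is symmetric. Then $p_j>z_0$, and $(p_j,q_j)$ is the set of $z\ge z_0$ with $\vartheta(z)>\vartheta(p_j)>0$. So the used endpoints in it belong to right chords $j'\in S'$. Since $\vartheta(p_{j'})\ge\vartheta(q_{j'})$, if $q_{j'}$ lies in the interval then so does $p_{j'}$. Conversely, every right chord with $p_j<p_{j'}<q_j<q_{j'}$ has $f_{j'}>0$, and lies in $S'$. Thus $\nu$ has the parity of the number of right chords of larger slope that cross $j$. By \eqref{gamma} the constant is positive. With Step 3 and Lemma~\ref{lem:config}, this proves positivity and (iii) for all $\omega$.
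\end{proof}

\section{Extension to localized perturbations}\label{sec:local}

\begin{proposition}\label{prop:local}
Let $V$ be nonresonant data of the form \eqref{data}. There are constants $C_\omega(V)>0$ such that, if $\bz_n$ approaches $(X,R)$ and $N_n=\sum_\omega N_\omega(\bz_n)$, then
\begin{equation}\label{asym2}
\frac1{N_n}\Bigl(Z_V(\bz_n+\bz)-\sum_\omega C_\omega(V)N_\omega(\bz_n)e^{\ell_\omega(\bz)}\Bigr)\longrightarrow0
\end{equation}
locally uniformly in $\bz\in\R^3$, together with all derivatives in $r$.
\end{proposition}

\begin{proof}
Write $V=V^0+W^0$, where $V^0$ is a Riemann potential of width $L_0$ and $W^0$ satisfies \eqref{W}. For integers $L\ge L_0$ let $V^L=V^0+\chi(L-|y|)W^0$, a Riemann potential of width $L$. The potentials $V^L$, $U_L=e^{\delta L}(V^{L+1}-V^L)$ and $e^{\delta L}(V-V^L)$ have tame bounds independent of $L$. Put $L_n=\lfloor t_n^{1/3}\rfloor$ and $g_n^L(\bz)=Z_{V^L}(\bz_n+\bz)/N_n$. In what follows $\bz$ is bounded, $n$ is large and $L<L_n$.

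Let $V'=V^L+\lambda U_L$ with $|\lambda|\le1$. For real $\bz$, Proposition~\ref{prop:leading} and convexity give
\[
e^{-CL}N_n\le Z_{V^0}^2/Z_{2V^0-V'}\le Z_{V'}\le e^{CL}N_n .
\]
By \eqref{convex}, $|\log g_n^{L+1}-\log g_n^L|\le CLe^{-\delta L}$. The same argument applies to $\log C_\omega$, so $C_\omega(V^L)$ converges to a positive limit, which we call $C_\omega(V)$.

It follows that $g_n^L$ is bounded for real $\bz$, uniformly in $L$ and $n$, and that $|g_n^{L+1}-g_n^L|\le CLe^{-\delta L}$ there. This difference is holomorphic in $r$, and is at most $e^{CL}$ for $|\Im r|\le1$. By the two-constants theorem it is at most $Ce^{-\delta L/2}$ for $|\Im r|\le c$, with $c>0$ independent of $L$ and $n$. Hence $g_n^{L_n}-g_n^L$ and each of its $r$-derivatives are $O(e^{-\delta L/2})$. Apply \eqref{asym} to $V^L$, let $n\to\infty$, and then let $L\to\infty$. This proves \eqref{asym2} with $Z_{V^{L_n}}$ in place of $Z_V$.

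Finally, $\log Z_V-\log Z_{V^{L_n}}$ is $O(t_ne^{-\delta L_n})$ by Lemma~\ref{lem:crude} and \eqref{convex}, and its $k$th derivative in $r$ is $O(t_n^k)$. By interpolation all these derivatives tend to zero.
\end{proof}

\section{Soliton resolution and Mach reflection}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textit{Part (iv).} Along a subsequence the ratios $N_\omega(\bz_n)/N_n$ converge to numbers $w_\omega\ge0$ with sum $1$. By \eqref{asym2}, $Z_V(\bz_n+\cdot)/N_n$ converges, with its $r$-derivatives, to
\begin{equation}\label{limit}
\tau=\sum_\omega w_\omega C_\omega(V)e^{\ell_\omega}>0.
\end{equation}
Equation \eqref{logKP} passes to the limit in distributions.

\textit{Part (i).} By \eqref{asym2} and Proposition~\ref{prop:leading}(i), along every sequence approaching $(X,R)$,
\begin{equation}\label{logZ}
\log Z_V(\bz_n)=t_n\max_\omega\cF_\omega(x_n/t_n,r_n/t_n)+O(\log t_n).
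\end{equation}
In particular $t^{-1}\log Z_V(t,tX,tR)\to\cF(X,R)$, at every point of $\Omega$. It follows that $\cF=\max_\omega\cF_\omega$ near $(X,R)$. For otherwise there would be points $(X_n,R_n)\to(X,R)$ at which the two differ, and \eqref{logZ} would fail along $t_n(1,X_n,R_n)$ for rapidly increasing $t_n$. Now (i) follows from \eqref{logZ} by compactness.

\textit{Part (ii).} If $\max_\omega\cF_\omega$ is differentiable at $(X,R)$, then all the numbers $\partial_r\ell_\omega$ agree. So every limit \eqref{limit} has $\partial_r^2\log\tau=0$.

\textit{Part (iii).} Consider the lines $\vartheta(p)=\vartheta(q)$, for endpoints $p<q$, and the parabolas $4R=(q+3X)(q-X)$, for endpoints $q$. On such a parabola $\vartheta(q)$ equals the value of $\vartheta$ at the critical point $-(3X+q)/2$. These curves are distinct, so only finitely many points lie on two of them. We discard these points.

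By Lemma~\ref{lem:config}, each optional chord and each pair of different patterns places $(X,R)$ on one of the curves. Three leading configurations would place it on two different curves. So there are at most two. If there is one, $\cF$ is $C^1$ nearby. If there are two, then $\ell_\omega-\ell_{\omega'}=\theta(q)-\theta(p)$ with $p\ne q$. Hence $\Gamma$ is locally the graph $\{\cF_\omega=\cF_{\omega'}\}$, which must be an arc of the curve through $(X,R)$. This proves the description of $\Gamma$.

Take a small closed box around a point of an arc, with the arc passing through its two sides $X=\text{const}$. Let $\sigma(X)$ be the mean of the two one-sided values of $\partial_R\cF$ on the arc, and put $g=\partial_r\log Z_V-\sigma(x/t)$. Consider any sequence with $t_n\to\infty$ and $(x_n,r_n)/t_n$ in the box. By \eqref{limit}, a subsequence of $g(t_n,x_n,r_n+\cdot)$ converges, with its derivatives, either to a translate of $\kappa\tanh\kappa r$, where $\kappa=\lim\kappa(x_n/t_n)$, or to a nonzero constant. If the limit point is off the arc, the limit is a constant with the sign of $R-\rho(X)$.

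So for large $t$ we have $\partial_rg>0$ at every zero of $g$, and $g(t,x,\cdot)$ has exactly one zero $r_*(t,x)$ in the box. If $r_n-r_*(t_n,x_n)$ is bounded, the limit is the hyperbolic tangent centered at that zero. If $|r_n-r_*(t_n,x_n)|\to\infty$, the limit is constant, since otherwise $g$ would have a second zero. As $\phi=-2\partial_rg$, this gives the soliton profile. Between $t\rho(x/t)$ and $r_*$, the functions $g$ and $\partial_R\cF-\sigma$ have opposite signs, and the second is bounded away from zero. Integrating their difference and using (i) gives $r_*-t\rho(x/t)=O(\log t)$.
\end{proof}

\begin{remark}[Coinciding endpoints]\label{rem:resonant}
Suppose only that chords on the same side have distinct slopes. Changing each $\kappa_j$ by at most $\epsilon$ makes the endpoints distinct, and changes $V$ by $\epsilon$ times a potential with fixed tame bounds. Lemma~\ref{lem:crude} does not use nonresonance, so by \eqref{convex} $\log Z_V$ changes by $O(\epsilon t)$. Since $\cF$ is continuous in the endpoints, $t^{-1}\log Z_V(t,tX,tR)\to\cF$ locally uniformly on $\Omega$. Hence $t\phi(t,tX,tR)\to-2\partial_R^2\cF$ in distributions.
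\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:mach}]
The data \eqref{Vshape} are of the form \eqref{data} and are nonresonant, and both chords have $\gamma=2$. At each point of $\Sigma$ we shall find a minimizer with $a<z_0<b$. The description of this case in Sections~\ref{sec:finite} and~\ref{sec:positive} is invariant under reflection, so we need not check that $z_0\le m$. By \eqref{Zomega}, the possible terms are
\[
1,\qquad E_+,\qquad E_-,\qquad\frac{k^2}{k^2-1}E_+E_-,\qquad cE_0 .
\]
The last corresponds to $|I'|=|J'|=1$. For a Riemann potential,
\[
c=\frac1{2(1+k)}\int_\R\psi^*(-k-1)\,\psi(k+1)\,du .
\]
In general $c$ is the limit of these numbers for $V^L$. It does not depend on $(X,R)$, and it is positive whenever this term is leading somewhere.

For $k>1$, take $z_0=0$ at the crossing point. Both summands in \eqref{shape} vanish, so $z_0$ is a minimizer. Both chords are optional and $I=J=\emptyset$. So the leading terms are the four terms of $\tau$.

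For $k<1$, write the endpoints as $k_1<k_2<k_3<k_4$, so that the right chord is $[k_2,k_4]$ and the left chord is $[k_1,k_3]$. By symmetry let $X\ge0$. Recall that $z_-+z_0+z_+=-3X$.
\begin{itemize}
\item On the stem take $z_0=-3X\in[k_2,0]$, so that $z_-=k_1$ and $z_+=k_4$. Both summands vanish. The leading terms are $1$ and $cE_0$, together with $E_+$ at the triple point $z_0=k_2$.
\item On the rest of the incident wave take $z_0=k_2$, so that $z_+=k_4$ and $z_-<k_1$. Both summands vanish. The leading terms are $1$ and $E_+$.
\item On the rest of the reflected wave take $z_0=k_2$, so that $z_-=k_1$ and $k_2<z_+<k_4$. The left summand vanishes and the right one takes its least value. The leading terms are $E_+$ and $cE_0$.
\end{itemize}
With $\vartheta_i=\vartheta(k_i)$, the five terms of $\tau$ grow at the rates $0$, $\vartheta_2-\vartheta_4$, $\vartheta_1-\vartheta_3$, $\vartheta_1-\vartheta_4$ and $\vartheta_2-\vartheta_3$. On the stem $\vartheta_2\le\vartheta_1=\vartheta_4<\vartheta_3$. On the incident wave $\vartheta_1<\vartheta_2=\vartheta_4<\vartheta_3$. On the reflected wave $\vartheta_4<\vartheta_1=\vartheta_2$ and $\vartheta_4<\vartheta_3$. So in each case the leading terms are exactly the terms of $\tau$ of largest rate.

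In all cases, \eqref{asym2} with $N_\omega=e^{\ell_\omega}$ gives $\phi+2\partial_r^2\log\tau\to0$ along sequences approaching a point of $\Sigma$. Near $\Sigma$, the function $\cF$ is the largest rate in $\tau$, and where this rate is attained only once both $\phi$ and $\partial_r^2\log\tau$ tend to zero. For $k<1$ this covers a neighborhood of $\Sigma$. For $k>1$ there remain the two lines through the crossing point. Near that point the sum in \eqref{shape} is still minimized at $z_0=0$, since each summand is, and the same argument applies.

The function $\tau$ for $k<1$ is an exact tau function: it is $\cD$ of a measure of rank one on $\{k_1,k_2\}\times\{k_3,k_4\}$, of the standard Gram form. If $W=0$, then $\psi(k+1)=\psi^*(-k-1)=e^{ku}\sech u$, and $\int e^{2ku}\sech^2u\,du=2\pi k/\sin\pi k$ gives $c$.

At $x=0$ the stem has height $2(1+k)^2$. For $k>1$, $\tau(t,0,r)$ is an exponential multiple of $\cosh2s+\sqrt{1-k^{-2}}$, where $s$ is a translate of $r$. So $2\partial_r^2\log\tau$ is largest at $s=0$, where it equals $8/(1+\sqrt{1-k^{-2}})$.
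\end{proof}

\appendix

\section{The Hermite kernel}

Kernels built from orthogonal polynomials and their Cauchy transforms, as below, are familiar from averages of ratios of characteristic polynomials \cite{BS}. We use the notation of the proof of Theorem~\ref{thm:gluing}, with $t,x,r$ fixed.

\begin{lemma}\label{lem:hermite}
We have $|C_N(q,p)|\le C\mathsf a_N(q)\mathsf b_N(p)$, where $\mathsf a_N(q_j)\mathsf b_N(p_j)\to0$ for right chords with $p_j<0$ and for left chords with $q_j>0$. On $\cP_\alpha$, on $\cQ_\beta$ and at the endpoints of the other chords, $\mathsf a_N(z),\mathsf b_N(z)\le Ce^{-\eta t(\Im z)^2/8}$, and $C_N(q,p)\to e^{\theta(p)-\theta(q)}/(q-p)$.
\end{lemma}

\begin{proof}
\textit{The Christoffel--Darboux form.} Define polynomials by
\[
\sum_{k\ge0}\pi_k(z)\frac{s^k}{\sqrt{k!}}=(8\pi T)^{1/4}e^{2\sqrt Tzs+s^2/2}.
\]
Since $gg^*=e^{2Tz^2}$, the functions $G_k=g\pi_k(z)$ and $F_k=g^*\pi_k(-z)$ are biorthonormal. They satisfy $zG_k=c_{k+1}G_{k+1}-c_kG_{k-1}$ and $zF_k=c_kF_{k-1}-c_{k+1}F_{k+1}$, with $c_k=\sqrt{k/4T}$. Put
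\[
F_k^\circ(p)=\Bigl(F_k,\frac{g(z)}{g(p)(p-z)}\Bigr),\qquad G_k^\circ(q)=\Bigl(\frac{g^*(z)}{g^*(q)(z-q)},G_k\Bigr).
\]
We claim that in all cases
\begin{equation}\label{CD}
C_N(q,p)=c_N\frac{G_N(q)F_{N-1}(p)+G_{N-1}(q)F_N(p)}{q-p},
\end{equation}
with $F^\circ$ in place of $F$ at $p_j$, $j\in\cJ_+$, and $G^\circ$ in place of $G$ at $q_i$, $i\in\cJ_-$. For $\sum_{k<N}G_k(q)F_k(p)$, the recurrences telescope. Next,
\[
G^j(q)=\frac{g(q)}{g(p_j)(q-p_j)}+\sum_{k<N}G_k(q)F_k^\circ(p_j).
\]
Multiply by $q-p_j$, and use $\frac{q-p_j}{p_j-z}=\frac{q-z}{p_j-z}-1$ in the integral that defines $F_k^\circ$. The first fraction gives the numerator of \eqref{CD}. The term $-1$ gives $-g(q)/g(p_j)$, which cancels. The formula for $F^i$ is symmetric. Finally, by orthogonality, $(F^i,G^j)$ is the pairing of $g^*(z)/(g^*(q_i)(q_i-z))$ with $G^j$. Insert \eqref{CD} for $G^j$, and use partial fractions and $(g^*,G^j)=0$. This gives the last case.

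So we may take $\mathsf a_N=\sqrt{2c_N}(|G_N|+|G_{N-1}|)$ and $\mathsf b_N=\sqrt{2c_N}(|F_N|+|F_{N-1}|)$, with the same convention. By the symmetry $(z,x)\mapsto(-z,-x)$ it suffices to study $G_k$ and $F_k^\circ$.

\textit{The polynomials.} Let $\Re z>0$, and put $w=z\sqrt{T/N}=w_1+iw_2$. Cauchy's formula on the circle $s=\sqrt Ne^{-v}$, $v=w_1-i\varphi$, and Stirling's formula give
\[
\sqrt{2c_N}\,G_N(z)=(1+o(1))\,e^{-zr+xz^2}\sqrt{N/\pi}\int_{-\pi}^\pi e^{N\Phi}\,d\varphi,
\]
where $o(1)$ does not depend on $z$, and
\[
\Phi=w^2+2w(e^{-v}-1)+\tfrac12(e^{-2v}-1)+v=(w-v)^2+wv^2-\tfrac23v^3+O(|w|^4+|v|^4).
\]
For $G_{N-1}$ the integrand has the extra factor $e^{-v}$. A direct computation gives
\[
\Re\Phi=\tfrac13w_1^3+O(w_1^4)-Q,\qquad Q=(w_2+e^{-w_1}\sin\varphi)^2+2w_1e^{-w_1}(1-\cos\varphi).
\]
For $w_1\le1$ we have $Q\ge w_1w_2^2/2$. Moreover $Nw^3=tz^3$, and $\int e^{-NQ/2}d\varphi=O(N^{-1/2})$ uniformly in $w_2$. Hence, for fixed $\Re z>0$ and $k=N-1,N$,
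\[
\sqrt{2c_N}\,|G_k(z)|\le Ce^{(|x|-t\Re z/4)(\Im z)^2}.
\]
On $\Re z=\beta$ the coefficient in the exponent is at most $-\eta t/8$. For fixed $z$, the substitution $\varphi=-w_2+N^{-1/2}\varphi'$ and dominated convergence give $\sqrt{2c_N}\,G_k(z)\to e^{-\theta(z)}$.

\textit{The Cauchy transforms.} For $p>0$, write $(p-z)^{-1}=\int_0^\infty e^{(z-p)s}ds$. The generating function gives
\[
g(p)F_k^\circ(p)=\frac{(8\pi T)^{-1/4}}{\sqrt{k!}}\int_0^\infty\Bigl(\frac s{2\sqrt T}\Bigr)^ke^{-s^2/8T-ps}\,ds .
\]
For $k=N-1$ the integrand is log-concave and concentrates at $s=2\sqrt{NT}(1+o(1))$. So $F_N^\circ(p)/F_{N-1}^\circ(p)\to1$. For $p=p_j$, the function \eqref{CD} has residue $1$ at $q=p$. Together with the limit of $G_k$, this gives $\sqrt{2c_N}\,F_k^\circ(p)\to e^{\theta(p)}$ for $k=N-1,N$.

\textit{Negative arguments.} By parity, $|G_k(-z)|=e^{2hz}|G_k(z)|$ and $|F_k^\circ(-z)|=e^{-2hz}|F_k^\circ(z)|$ for $z>0$. So a right chord with $p_j<0$ has
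\[
\mathsf a_N(q_j)\mathsf b_N(p_j)\le Ce^{2h(p_j-\min\{q_j,0\})}\longrightarrow0 .\qedhere
\]
\end{proof}

\section{A saddle point near a pole}

The transition below is the same kind as in spiked random matrix ensembles \cite{BBP}.

\begin{lemma}\label{lem:saddle}
In the boundary case, let $l\ge1$, let $\bz_n$ approach $(X,R)$, and let $a_n\to z_0$ be the point of local minimum of $\theta$ at $\bz_n$. Then
\[
\cI[H]=\bigl(H(z_0,\dots,z_0)+o(1)\bigr)\cI[1],
\]
uniformly over symmetric $H$ that are holomorphic for $|\Re\xi_k-z_0|\le2\eta$ and satisfy $|H|\le\prod_ke^{\sqrt{t_n}(\Im\xi_k)^2}$. For large $n$, the sign of $\cI[1]$ depends only on $l$, $\varepsilon$ and $\zeta$. Moreover,
\[
\log|\cI[1]|=(l-1)\theta(a_n)+\theta(a_n^*)+O(\log t_n),
\]
where $a_n^*=z_0$ if $\varepsilon=1$ and $z_0$ lies between $a_n$ and $\zeta$, and $a_n^*=a_n$ otherwise.
\end{lemma}

\begin{proof}
On $\Re\xi=\sigma$ we have $|e^{\theta(\xi)}|=e^{\theta(\sigma)-\theta''(\sigma)(\Im\xi)^2/2}$, and $\theta''\asymp t_n$ in the strip. This dominates the growth of $H$, and justifies the limits below. Put $\lambda=\theta''(a_n)^{1/2}$, $H_0=H(z_0,\dots,z_0)+o(1)$ and $\varsigma=(-1)^{l(l-1)/2}$, and let $c$ denote positive constants. We always substitute $\xi_k=a_n+v_k/\lambda$.

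If $\varepsilon=0$, move the lines to $a_n$. This gives $\cI[H]=c\varsigma H_0\lambda^{-l^2}e^{l\theta(a_n)}$. Now let $\varepsilon=1$ and $\zeta>z_0$. The case $\zeta<z_0$ is symmetric, with an extra sign $(-1)^l$. Passing to a subsequence, we may assume that $s_n=\lambda(z_0-a_n)$ has a limit $s\in[-\infty,\infty]$.

If $s=-\infty$, the lines can be moved to $a_n$ without crossing the pole, and
\[
\cI[H]=c\varsigma H_0\,\lambda^{l-l^2}|s_n|^{-l}e^{l\theta(a_n)}.
\]
If $s=+\infty$, moving the lines to $a_n$ crosses the pole. Because of the factor $\Delta^2$, a residue can be taken in only one variable. The residue terms give
\[
c\varsigma H_0\,\lambda^{l-l^2}s_n^{l-1}e^{(l-1)\theta(a_n)+\theta(z_0)}.
\]
Since $\theta(a_n)\le\theta(z_0)$, the remaining integral is smaller by a factor $O(s_n^{1-2l})$.

If $s$ is finite, move the lines to $\Re v_k=s+1$. Then $\cI[H]=H_0\lambda^{l-l^2}e^{l\theta(a_n)}\mathcal K(s)$, where
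\[
\mathcal K(s)=\int\Delta(v)^2\prod_k\frac{e^{v_k^2/2}}{v_k-s}\frac{dv_k}{2\pi i}=c\varsigma\int_0^\infty y^{l-1}e^{sy-y^2/2}\,dy .
\]
To obtain the last equality, write $\Delta(v)/\prod(v_k-s)$ as $(-1)^{l-1}$ times the determinant of the functions $1,v,\dots,v^{l-2},(v-s)^{-1}$. Write $\Delta(v)\prod e^{v_k^2/2}$ as the determinant of the functions $\partial_v^je^{v^2/2}$, $j<l$. After Andr\'eief's identity and integration by parts, the matrix is triangular.

In all three cases the sign is $\varsigma$, and the prefactor lies between two powers of $t_n$. The lemma follows.
\end{proof}

\end{document}
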